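\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbh}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{Dense orbits from every point of a polygonal billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be any polygon and $x$ any point of $P$. We prove that in almost every direction the billiard trajectory starting at $x$ is dense in $P$, and that it is dense in the whole phase space if $P$ is irrational. It follows that the set left dark by a point source of light in a mirrored polygonal room is totally disconnected. It also follows that finitely many disjoint segment mirrors let almost every ray from a point source escape, which proves a conjecture of O'Rourke and Petrovici.
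\end{abstract}
\maketitle

\section{Introduction}

How much of a billiard table can be seen from one of its points? Bobok and Troubetzkoy showed that a rational polygon can be recovered, up to the natural equivalence, from the combinatorics of one generic orbit or from the homotopy classes of its periodic orbits \cite{BT1,BT2,BT3}. Their arguments use the fact that in a rational polygon, from any point and in all but countably many directions, the orbit fills its invariant surface \cite{ZK,MT}. For irrational polygons their substitute is much weaker: an orbit in a non-exceptional direction takes infinitely many directions \cite[Theorem 4.1]{BT1}.

The same gap appears in the illumination problem \cite{K}. A room with curved mirrored walls can have an open region which receives no light from a given source \cite{PP}. A polygonal room can have a dark point \cite{T}, but in a rational polygon each source leaves only finitely many points dark \cite{LMW}. As far as we know, it has remained open whether an irrational polygon can have a dark region. In a similar spirit, O'Rourke and Petrovici conjectured that finitely many disjoint segment mirrors cannot trap all the light from a point source \cite{OP}. Milovich proved this for mirrors at rational angles \cite{Mi}. Individual rays can be trapped, even aperiodically \cite{MSZ}.

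In this article we show that in every polygon, from every point, the trajectory in almost every direction is dense in the table. If the polygon is irrational, it is dense in the three-dimensional phase space (Theorem \ref{main}). Holes and two-sided mirrors are allowed. We deduce that the dark set of any source is totally disconnected (Corollary \ref{dark}), and that the conjecture of O'Rourke and Petrovici holds in a strong form: almost every ray escapes (Corollary \ref{trap}). We also obtain the orbits with dense foot points which are required in the definitions of order and code equivalence (Corollary \ref{code}), and we show that a polygon with the finite blocking property is rational (Corollary \ref{block}).

Dense orbits in phase space were known for a dense $G_\delta$ set of polygons \cite{ZK,KMS} and for polygons with very well approximable angles \cite{V}. The recent preprint \cite{OA} proves ergodicity for all irrational triangles. Ergodicity does not address the questions above, since the rays from a given source form a null set of the phase space. We do not decide whether the dark set has zero area, or whether some source lights the whole polygon. Nor do we extend the rigidity theorem of \cite{BT3} on periodic orbits; for the existence of such orbits see the preprint \cite{F}.

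The proof is in Section \ref{rays} and is self-contained. We make a small part of the phase space absorbing, and build an invariant function with a logarithmic peak along every ray issuing from a vertex. The source counts as a vertex. We then estimate the Dirichlet integral of the angular average of this function in two ways. The lower bound is proportional to the measure of all the rays from the vertices, and the upper bound to the measure of the absorbed ones. The two constants agree, so almost every ray is absorbed. The energy identity for angular Fourier modes which we use goes back to Guillemin and Kazhdan \cite{GK}, and was applied to flat cone surfaces by Forni and Moll \cite{FM}. Our use of it was prompted by \cite{OA}.

\section{Rays on flat surfaces}\label{rays}

A \emph{flat surface} is a closed, connected, oriented surface $S$ glued from finitely many Euclidean triangles. Its \emph{holonomy group} consists of the rotations given by parallel transport along loops avoiding the cone points. The directions at a point $p\in S$ form a circle whose length is the total angle at $p$. A \emph{ray} from $p$ is a straight line starting at $p$, continued until it meets a cone point. Only countably many rays from $p$ meet a given finite set, as one sees by unfolding chains of triangles.

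This section is devoted to the following theorem.

\begin{theorem}\label{flat}
Let $S$ be a flat surface with infinite holonomy group and let $p$ be any point of $S$. For almost every direction at $p$ the ray is infinite, and its velocity vectors are dense in the unit tangent bundle of the complement of the cone points.
\end{theorem}

\subsection{Sheets and gates}

Fix a triangulation of $S$ by Euclidean triangles. Its vertices include the cone points and may include regular points. Let $\alpha$ be the sum of all the angles of all the triangles. Fix an edge $\sigma$, of length $\ell$, and a non-empty open arc $I$ in the circle of parallel unit vector fields along $\sigma$.

A \emph{frame} on a triangle $\Delta$ is a parallel unit vector field $\xi$ on $\Delta$. For each frame we take a copy $(\Delta,\xi)$ of the triangle, called a \emph{sheet}. Two sheets over adjacent triangles are glued along their common open edge when their frames agree there, with one exception: we do not glue along $\sigma$ if the frame belongs to $I$. The unglued edges are called \emph{gates}. There are two gates for each $\xi\in I$.

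Let $\cL$ be the resulting space, with the vertices removed. It is a disjoint union of connected flat surfaces, the \emph{leaves}, whose boundaries consist of gates. On each sheet we use an isometric, positively oriented complex coordinate in which $\xi=1$. The gluings are then translations, so a direction $\theta\in\bbr/2\pi\mathbb Z$ has a meaning on all of $\cL$.

We write $d\xi$ for Lebesgue measure on a circle of frames, normalized to have mass one. Parallel transport preserves it. Integrals over $\cL$, and the $L^2$ norm $\|\cdot\|$, refer to area times $d\xi$. The set of gates $\gamma$ consists of two copies of $I$ and inherits a measure $d\gamma$ from $d\xi$. The angular measures $d\theta$ and $d\varphi$ below are not normalized.

A \emph{separatrix} is a straight line in a leaf which starts at a vertex and is stopped when it reaches a vertex or a gate. It is specified by its initial direction $\varphi$ at a vertex of $S$ and by its initial frame $\xi$. The set of all separatrices has measure $\alpha$ with respect to $d\varphi\,d\xi$. A separatrix is \emph{absorbed} if it ends transversally on a gate. Let $\beta\le\alpha$ be the measure of the set of absorbed separatrices.

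\begin{proposition}\label{absorb}
If the holonomy group is infinite, then $\beta=\alpha$.
\end{proposition}

The proof takes five lemmas. Let $\Omega$ be the set of pairs $\omega=(\gamma,\theta)$, where $\gamma$ is a gate and $\theta$ points from $\gamma$ into its sheet. It has the finite measure $d\omega=d\gamma\,d\theta$. Identify $\gamma$ with $(0,\ell)$, let $\theta_\gamma$ be its direction, and put
$$s(\omega)=|\sin(\theta-\theta_\gamma)|.$$
Let $F(\omega)\subset(0,\ell)$ be the set of points from which the line in direction $\theta$ runs into a vertex before it reaches a gate.

\begin{lemma}\label{count}
We have $\int_\Omega \#F(\omega)\,d\omega=\beta$. In particular $F(\omega)$ is finite for almost every $\omega$.
\end{lemma}

\begin{proof}
Reversing orientation gives a bijection between the absorbed separatrices and the pairs $(\omega,\tau)$ with $\tau\in F(\omega)$. Divide the absorbed separatrices into countably many Borel classes, according to the corner of a triangle in which they start and the sequence of edges which they cross. Within one class, $\varphi$ varies in an interval shorter than $\pi$. In angular coordinates the frame at the gate is $\xi+\mathrm{const}$, and $\theta=\varphi-\xi+\mathrm{const}$. So the map $(\varphi,\xi)\mapsto\omega$ is injective and measure preserving on each class. Now sum over the classes.
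\end{proof}

The form $dy_\theta=\im(e^{-i\theta}d\zeta)$, where $\zeta$ is the coordinate on a sheet, measures displacement across the direction $\theta$. For $x\in\cL$ define
$$d(x,\theta)=\inf\int|dy_\theta|,$$
the infimum being taken over the polygonal paths in the leaf of $x$ which start at $x$ and end at a vertex.

\begin{lemma}\label{distance}
(i) The function $d$ is Borel, and $d(x,\theta+\pi)=d(x,\theta)$. For fixed $\theta$ it is $1$-Lipschitz on each sheet, continuous across glued edges, and constant on segments of direction $\theta$. It is at most the distance from $x$ to the vertices of its sheet.

(ii) If $\omega=(\gamma,\theta)$ and $F(\omega)$ is finite, then for $\tau\in\gamma$
$$d(\tau,\theta)=s(\omega)\,\dist\big(\tau,F(\omega)\cup\{0,\ell\}\big).$$
\end{lemma}

\begin{proof}
(i) For paths crossing a prescribed finite sequence of edges, the infimum is continuous in the point, the frame and $\theta$. Such a sequence is allowed for a closed set of frames, and there are countably many sequences. Hence $d$ is Borel. The other assertions follow directly from the definition.

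(ii) To get the inequality $\le$, move along $\gamma$ to the nearest point of $F(\omega)\cup\{0,\ell\}$ and then, if necessary, in the direction $\theta$ to a vertex.

Conversely, let $\tau$ lie in a component $(a,b)$ of $(0,\ell)\setminus F(\omega)$. The lines in direction $\theta$ from $(a,b)$ meet no vertex. By connectedness they all cross the same sequence of edges, and either all continue forever or all end on the same gate. Thus they sweep out the image of a planar strip, taken without its two lateral sides, under a local isometry of surfaces with boundary. Consider a polygonal path from $\tau$ with
$$\int|dy_\theta|<s(\omega)\min(\tau-a,b-\tau).$$
It lifts to a compact part of this strip, because it cannot reach the lateral sides and cannot pass through a gate. So it does not end at a vertex.
\end{proof}

\subsection{Two estimates of a Dirichlet integral}

For $J\ge1$ let
$$f(r)=\begin{cases}1,& r\le e^{-J},\\ J^{-1}\log(1/r),& e^{-J}\le r\le1,\\ 0,& r\ge1.\end{cases}$$
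Define
$$u(x,\theta)=f\big(d(x,\theta)\big),\qquad u_n(x)=\frac1{2\pi}\int_0^{2\pi}u(x,\theta)e^{-in\theta}\,d\theta .$$
We suppress the dependence on $J$. We will bound $J\|\nabla u_0\|^2$ from above and from below as $J\to\infty$.

The upper bound uses a computation in the upper half-plane $\bbh$. Fix a compactly supported Lipschitz function $\chi\colon\overline\bbh\to[0,1]$ which equals $1$ within distance $1$ of $[0,\ell]$. For a finite set $F\subset(0,\ell)$ and $0<s\le1$ put
\begin{equation}\label{w}
w=\chi\, f\big(s\dist(\cdot,F\cup\{0,\ell\})\big),\qquad w^*=\chi\, f\big(\dist(\cdot,\{0,\ell\})\big),
\end{equation}
and
$$E_J(F,s)=J\int_\bbh|\nabla(w-w^*)|^2.$$

\begin{lemma}\label{half}
There is a constant $C$, depending only on $\chi$, such that
$$E_J(F,s)\le C(1+\#F+\log^2s)$$
for all $J\ge1$. Moreover $\limsup_{J\to\infty}E_J(F,s)\le\pi\,\#F$.
\end{lemma}

\begin{proof}
If $Z\subset\bbr$ is finite and $0<a<b$, polar coordinates about the points of $Z$ give
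\begin{equation}\label{annulus}
\int_{\bbh\cap\{a<\dist(\cdot,Z)<b\}}\dist(\cdot,Z)^{-2}\le\pi\,\#Z\,\log(b/a).
\end{equation}
Let $\rho=\dist(\cdot,\{0,\ell\})$ and $\rho_F=\dist(\cdot,F)$. Since $f$ is non-increasing, $w-w^*=\chi(g_1+g_2)$, where
$$g_1=\big(f(s\rho_F)-f(s\rho)\big)_+,\qquad g_2=f(s\rho)-f(\rho).$$

If $F$ is empty then $g_1=0$. Otherwise let $\delta=\dist(F,\{0,\ell\})>0$. Where $g_1>0$ we have $\rho_F<\rho$, hence $\rho>\delta/2$. By \eqref{annulus},
$$\int_\bbh|\nabla f(s\rho_F)|^2\le\frac{\pi\#F}{J},\qquad
\int_{\{\rho>\delta/2\}}|\nabla f(s\rho)|^2\le\frac{2\pi\varepsilon_J}{J},$$
where $\varepsilon_J=\min\{1,\,J^{-1}\log_+(2/(s\delta))\}$. Put $\varepsilon_J=0$ if $F$ is empty.

The gradient of $g_2$ has norm at most $1/(J\rho)$, and it vanishes unless $\rho\in[e^{-J},e^{-J}/s]\cup[1,1/s]$. Hence
$$\int_\bbh|\nabla g_2|^2\le4\pi J^{-2}\log(1/s).$$
Finally, where $\nabla\chi\ne0$ we have $\rho,\rho_F\ge1$, so $0\le g_1+g_2\le J^{-1}\log(1/s)$ there.

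The triangle inequality in $L^2(\bbh)$ now gives
$$E_J(F,s)^{1/2}\le(\pi\#F)^{1/2}+(2\pi\varepsilon_J)^{1/2}+C'J^{-1/2}\big(1+\log(1/s)\big).$$
Both assertions follow, since $\varepsilon_J\le1$ and $\varepsilon_J\to0$.
\end{proof}

\begin{lemma}\label{upper}
$\limsup_{J\to\infty}J\|\nabla u_0\|^2\le\beta$.
\end{lemma}

\begin{proof}
Let $\partial=\partial/\partial\zeta$ and $\dbar=\partial/\partial\bar\zeta$, so that $|\nabla g|^2=2(|\partial g|^2+|\dbar g|^2)$. For a Lipschitz function $g$ on a triangle $\Delta$, Stokes' formula reads
\begin{equation}\label{stokes}
\int_\Delta\big(|\partial g|^2-|\dbar g|^2\big)=\frac12\im\int_{\partial\Delta}\bar g\,dg .
\end{equation}
It also holds on $\bbh$ if $g$ has compact support.

{\bf I.} For fixed $J$ the functions $u(\cdot,\theta)$ are uniformly Lipschitz on the sheets. So each $u_n$ is Lipschitz, and $\sum_n\|\nabla u_n\|^2<\infty$ by Parseval's identity. Since $u(\cdot,\theta)$ is constant in the direction $\theta$, we have $e^{i\theta}\partial u+e^{-i\theta}\dbar u=0$ almost everywhere. Taking Fourier coefficients,
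$$\partial u_{n-1}+\dbar u_{n+1}=0 .$$
Thus $\|\partial u_n\|=\|\dbar u_{n+2}\|$. As $u_0$ is real and $\|\partial u_n\|\to0$, we get the telescoping series
\begin{equation}\label{telescope}
\|\nabla u_0\|^2=4\|\partial u_0\|^2=4\sum_{j\ge1}\big(\|\dbar u_{2j}\|^2-\|\partial u_{2j}\|^2\big).
\end{equation}
Apply \eqref{stokes} to $u_n$ on every sheet and integrate over the frames. The two contributions of each glued edge cancel, and only the gates remain. Therefore
\begin{equation}\label{gates}
\big|\,\|\dbar u_n\|^2-\|\partial u_n\|^2\big|\le\int|a_n(\gamma)|\,d\gamma,
\qquad a_n(\gamma)=\frac12\im\int_\gamma\bar u_n\,du_n .
\end{equation}

{\bf II.} Fix a gate $\gamma$ such that $F(\gamma,\theta)$ is finite for almost every inward direction $\theta$. By Lemma \ref{count} almost every gate has this property. Define $w(\cdot,\theta)$ by \eqref{w} with $F=F(\gamma,\theta)$ and $s=s(\gamma,\theta)$, and extend it to be $\pi$-periodic in $\theta$. These functions are uniformly Lipschitz and have a common compact support. Let $w_n$ be their Fourier coefficients in $\theta$.

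By Lemma \ref{distance}, $w_n=u_n$ on $(0,\ell)$. On the rest of the real line the nearest point of $F\cup\{0,\ell\}$ is $0$ or $\ell$, so there $w$ depends on $\theta$ only through $|\sin(\theta-\theta_\gamma)|$. Hence $e^{in\theta_\gamma}w_n$ is real on $\bbr\setminus(0,\ell)$, and $\im(\bar w_n\,dw_n)$ vanishes on this set. By \eqref{stokes} on $\bbh$,
\begin{equation}\label{area}
|a_n(\gamma)|=\Big|\int_\bbh\big(|\partial w_n|^2-|\dbar w_n|^2\big)\Big|\le\frac12\int_\bbh|\nabla w_n|^2 .
\end{equation}

The function $w^*$ does not depend on $\theta$, so for $n\ne0$ the $w_n$ are also the Fourier coefficients of $w-w^*$. Using $w_{-n}=\bar w_n$, Parseval's identity and $\pi$-periodicity, we obtain
\begin{equation}\label{parseval}
2\sum_{n>0}\int_\bbh|\nabla w_n|^2\le\frac1{2\pi}\int_0^{2\pi}\!\!\int_\bbh|\nabla(w-w^*)|^2\,d\theta
=\frac1{\pi J}\int E_J(F,s)\,d\theta ,
\end{equation}
where the last integral is over the inward directions.

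{\bf III.} Together, \eqref{telescope}--\eqref{parseval} give
$$J\|\nabla u_0\|^2\le\frac1\pi\int_\Omega E_J\big(F(\omega),s(\omega)\big)\,d\omega .$$
The function $1+\#F+\log^2s$ is integrable on $\Omega$. By Lemma \ref{half} and the reverse Fatou lemma, the upper limit of the right side is at most $\int_\Omega\#F\,d\omega$. This equals $\beta$ by Lemma \ref{count}.
\end{proof}

\begin{lemma}\label{lower}
If the holonomy group is infinite, then $\liminf_{J\to\infty}J\|\nabla u_0\|^2\ge\alpha$.
\end{lemma}

\begin{proof}
We first show that $\int_\cL u_0\to0$. By Lemmas \ref{count} and \ref{distance}(ii), we have $d(\tau,\theta)>0$ for almost every gate $\gamma$, direction $\theta$ and point $\tau\in\gamma$. By dominated convergence,
$$\int\!\!\int_\gamma u_0\,d\tau\,d\gamma\to0 .$$

The holonomy group is dense in the circle. So every frame on every triangle can be transported, along a finite chain of adjacent triangles, to an element of $I$ on $\sigma$. Since $I$ is open and the circle is compact, finitely many chains serve for all frames. Lift such a chain to the leaf and stop it at the first gate which it has to cross.

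On a sheet, the mean of $u_0$ over the triangle and its mean over any edge differ by at most a constant times the $L^2$ norm of $\nabla u_0$ on that sheet. This follows from the Poincar\'e and trace inequalities. Add these inequalities along the chains and integrate over the frames. There are finitely many chains and transport preserves $d\xi$, so
$$\int_\cL u_0\le C\int\!\!\int_\gamma u_0\,d\tau\,d\gamma+C\|\nabla u_0\|$$
with $C$ independent of $J$. The right side tends to $0$ by Lemma \ref{upper}.

Now fix $r_0\le1$ smaller than half of every altitude of every triangle, and take $J$ so large that $e^{-J}<r_0/2$. Use polar coordinates $(r,\varphi)$ in each corner of each sheet. By Lemma \ref{distance}(i), $u_0=1$ for $r\le e^{-J}$. For $r_0/2\le r\le r_0$ and almost every $\varphi$, the Cauchy--Schwarz inequality gives
$$1-2u_0(r,\varphi)\le\big(1-u_0(r,\varphi)\big)^2
\le\Big(\int_{e^{-J}}^r|\nabla u_0|\,dt\Big)^2
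\le J\int_0^{r_0}|\nabla u_0|^2\,t\,dt .$$
Integrate over $\varphi$ and $\xi$, sum over the corners, and average over $r$. The sectors are disjoint and their angles add up to $\alpha$. We obtain
$$\alpha-C''\int_\cL u_0\le J\|\nabla u_0\|^2,$$
with $C''$ depending only on $r_0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{absorb}]
Lemmas \ref{upper} and \ref{lower} give $\alpha\le\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Let $W$ be a non-empty open set of unit tangent vectors. Take a fine triangulation with $p$ as a vertex. We can then choose an edge $\sigma$, an arc $I$ and $\eta>0$ so that $W$ contains every unit vector based on $\sigma$ whose angle with some element of $I$ is less than $\eta$.

By Proposition \ref{absorb} and Fubini's theorem, for almost every direction $\varphi$ at $p$ the separatrix $(\varphi,\xi)$ is absorbed for almost every $\xi$. Choose such a $\xi$ at an angle less than $\eta$ from the ray. Parallel transport preserves this angle, so the ray reaches $\sigma$ with its velocity in $W$.

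To finish, let $W$ run through a countable base, and discard the countably many rays which meet a cone point.
\end{proof}

\section{Polygonal billiards}

A \emph{table} $P$ is a bounded component of the complement of finitely many closed segments in the plane, completed in its inner metric. This includes polygons with holes and with two-sided mirrors. Trajectories reflect in the sides and stop at the corners.

Let $D$ be the group generated by the linear parts of the reflections in the sides. The table is \emph{rational} if $D$ is finite and \emph{irrational} otherwise. For a direction $\theta$, let $R_\theta$ be the closure of the set of phase points with direction in $D\theta$. If $P$ is rational this is the usual invariant surface. If $P$ is irrational it is the whole phase space.

Gluing two copies of $P$ along their boundaries gives a flat surface, the pillowcase of \cite{BT3}. Its rays project to billiard trajectories. Its holonomy group contains the product of any two of the generating reflections of $D$, so it is infinite when $P$ is irrational.

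We recall three known results. The first is the minimality theorem for compact connected translation surfaces, applied to $R_\theta$.

\begin{proposition}[\cite{ZK,MT}]\label{rational}
If $P$ is rational, then for all but countably many $\theta$ every infinite forward orbit with initial direction $\theta$ is dense in $R_\theta$.
\end{proposition}

The rest of this section is needed only for Corollary \ref{code}. Here polygons are simply connected, and their sides are numbered counterclockwise. The \emph{code} of an orbit of the billiard map is the sequence of sides which it hits. Let $B(P)$ be the set of codes of bi-infinite orbits.

\begin{theorem}[\cite{GKT}]\label{gkt}
A point with a periodic forward code is periodic. A non-periodic forward code belongs to at most one point.
\end{theorem}

\begin{theorem}[\cite{DELS}]\label{dels}
If $B(P)=B(Q)$, then either $P$ and $Q$ are similar, or they are affinely equivalent and all their angles are multiples of $\pi/2$.
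\end{theorem}

\begin{lemma}\label{bounce}
If $P$ and $Q$ have forward orbits which are dense in their phase spaces and have the same code, then $B(P)=B(Q)$.
\end{lemma}

\begin{proof}
Denote the two orbits of the billiard maps by $(x_n)$ and $(y_n)$. Let $b\in B(P)$ be the code of a phase point $z$. By symmetry it suffices to show that $b\in B(Q)$. Choose $n_k\to\infty$ with $x_{n_k}\to z$. Then the code of $y_{n_k}$ agrees with $b$ on any given finite window when $k$ is large.

Suppose that $b$ is periodic, and let $c$ be a period word of even length. Unfolding $Q$ along $c$ gives an orientation preserving isometry $g$. All powers of $c$ occur in $Q$, and trajectories with many reflections are long, so $g$ is a translation. Two consecutive passages of a trajectory through $c$ unfold, in the same corridor, to parallel segments. The parallelogram between them contains no corner, and one of its diagonals joins a point to its image under $g$. This diagonal gives a periodic trajectory with code $b$.

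Suppose that $b$ is not periodic, and fix $N$. Take bi-infinite trajectories parallel to that of $z$, one on each side, so close that their codes agree with $b$ on $[-N,N]$. By Theorem \ref{gkt} each of these codes differs from $b$ both in the future and in the past. By density there are $m^-,m^+$ such that $x_{m^\pm}$ reproduce these two codes up to and including the first differences.

Two segments which cross an unfolded corridor meet exactly when their endpoints are linked on its boundary. If they start on different sides and end on different sides, then the codes alone decide whether they are linked, and if not, which one lies to the left. Hence for all large $k$ the trajectory of $y_{n_k}$ runs between those of $y_{m^-}$ and $y_{m^+}$ during the times $[-N,N]$. The closed region between these two contains no corner. So any limit point of $(y_{n_k})$ has code $b$ on $[-N,N]$. Since $N$ is arbitrary, $b\in B(Q)$.
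\end{proof}

\section{The Results}

\begin{theorem}\label{main}
Let $P$ be any table and let $x$ be any point of $P$, possibly on a side or at a corner. For almost every direction $\theta$ at $x$, the billiard orbit is defined for all positive times and is dense in $R_\theta$. In particular the trajectory is dense in $P$, and if $P$ is irrational the orbit is dense in the whole phase space.
\end{theorem}

\begin{proof}
Only countably many trajectories from $x$ hit a corner. For rational $P$ apply Proposition \ref{rational}. For irrational $P$ apply Theorem \ref{flat} to the pillowcase and a lift of $x$, and project to $P$.
\end{proof}

A point is \emph{lit} by $x$ if some trajectory from $x$ reaches it, and \emph{dark} otherwise. By a \emph{continuum} we mean a compact connected set with more than one point.

\begin{corollary}\label{dark}
Let $P$ be any table and $x\in P$. Every continuum in $P$ is met by almost every trajectory from $x$. Consequently:
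\begin{enumerate}
\item the points lit by $x$ contain an open dense set, and the dark set is totally disconnected;
\item a light source occupying any continuum, however small, lights every point of $P$.
\end{enumerate}
\end{corollary}

\begin{proof}
A continuum contains arbitrarily small continua through each of its points. So we may assume that the continuum, lifted to one half of the pillowcase, lies in a flat disc without corners. Choose two of its points $a\neq b$. Every chord of the disc which strictly separates $a$ from $b$ meets the continuum. The unit vectors along such chords form an open set, which meets $R_\theta$ for all but finitely many $\theta$. The first assertion now follows from Theorem \ref{main}.

The lit points other than corners form an open set. Its complement is compact and contains no continuum, since it consists of the dark points and finitely many corners. This proves (1). Reversing the trajectories proves (2).
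\end{proof}

\begin{corollary}\label{trap}
Let $Z$ be a finite union of closed segments in the plane, regarded as two-sided mirrors. Let $x$ lie in the unbounded component of the complement of $Z$. Then almost every light ray from $x$ escapes to infinity. If the segments are disjoint, this holds for every $x\notin Z$.
\end{corollary}

\begin{proof}
Take an open square containing $Z$ and $x$. Let $P$ be the table given by the component of $x$ in the square with $Z$ removed. The sides of the square are sides of $P$, so by Corollary \ref{dark} almost every trajectory from $x$ reaches one of them. Until then it coincides with the light ray. At that moment the light ray leaves the square, and it never returns. For the last assertion, note that finitely many disjoint segments do not separate the plane.
\end{proof}

We return to the setting of \cite{BT1,BT2,BT3}.

\begin{corollary}\label{code}
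From every point of a side of a polygon, almost every orbit has foot points which are dense in the boundary.

Let $P,Q$ be simply connected irrational polygons, and let $x,y$ be points of their sides. There are sets of directions of full measure at $x$ and at $y$ with the following property. If orbits from $x$ and $y$ with directions in these sets have the same code, then $P$ and $Q$ are similar.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem \ref{main}. For the second, take the directions given by that theorem, and apply Lemma \ref{bounce} and Theorem \ref{dels}.
\end{proof}

A pair $x,y$ is \emph{finitely blocked} if some finite subset of $P\setminus\{x,y\}$ meets every trajectory from $x$ to $y$. A table has the \emph{finite blocking property} if every pair is finitely blocked \cite{Gu}. The next result reduces the study of this property to translation surfaces, for which see \cite{LMW}.

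\begin{corollary}\label{block}
In an irrational table, the pairs of interior points which are not finitely blocked form a residual set.
\end{corollary}

\begin{proof}
Given two open arcs of directions, consider the pairs $(x,y)$ joined by a trajectory whose initial and final directions lie in these arcs. They form an open set, which is dense by Theorem \ref{main}. So for a residual set of $(x,y)$, the pairs of initial and final directions are dense in the torus.

Each link of a trajectory from $x$ to $y$ lies on the line through $gx$ and $hy$, where $g,h$ belong to a countable group of isometries. Coincidence of two such lines, and concurrence of three, are polynomial conditions on $(x,y)$. Passing to a smaller residual set, we may assume that each of these conditions which holds at $(x,y)$ holds identically.

Fix $m\ne x,y$, and consider the lines of all links through $m$. We can continue $m$ to a smooth function of $(x,y)$ which stays on all these lines. If two of them are distinct we take their intersection, and otherwise we project $m$ to their common line. Let $A,B$ be the partial derivatives of this function in $x$ and in $y$.

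For one of the lines let $\nu$ be a unit normal, and write $m=(1-t)gx+t\,hy$ with $0<t<1$. Differentiating and pairing with $\nu$ gives
$$A^T\nu=(1-t)g_0^{-1}\nu,\qquad B^T\nu=t\,h_0^{-1}\nu,$$
where $g_0,h_0$ are the linear parts of $g,h$. The vectors $g_0^{-1}\nu$ and $h_0^{-1}\nu$ are normal to the initial and final directions of the trajectory. So, up to signs, these directions are determined by $\nu$ through the fixed matrices $A,B$. For trajectories through $m$ they therefore lie on a semialgebraic curve in the torus. Finitely many such curves are not dense, so no finite set blocks the pair.
\end{proof}

\begin{example}
The straightness of the mirrors is essential in Corollary \ref{trap}. Take the closed upper half of the circle of radius $1$ and the closed lower half of the circle of radius $2$, both centered at the origin. These two mirrors are disjoint. Every non-horizontal ray from the origin meets them perpendicularly and stays on one line forever. If the two arcs are replaced by inscribed polygonal lines, however fine, then almost every ray from the origin escapes.
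\end{example}

\end{document}
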